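# Kobayashi and algebraic hyperbolicity of varieties with a big reductive local system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quasi-projective manifold of log general type carrying a big reductive complex local system is pseudo-Kobayashi hyperbolic and pseudo-algebraically hyperbolic, and satisfies an orbifold big Picard theorem. We deduce Deng's theorems on Picard and algebraic hyperbolicity under a hypothesis on monodromy alone.

## 1. Introduction

A *log pair* $(X,D)$ is a smooth complex projective variety with a simple normal crossing divisor. We write $U=X\setminus D$ and measure degrees with a fixed very ample $\mathcal O_X(1)$.

A representation $\varrho:\pi_1(U)\to GL_N(\mathbb C)$ is *big* if it has infinite image on the normalization of every positive-dimensional subvariety through a very general point. It is *reductive*, or has *semisimple monodromy*, if the identity component of the Zariski closure of its image is reductive, or semisimple. Hyperbolicity modulo a subset is defined as in [De], and "pseudo" means modulo a proper Zariski closed subset.

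### Previous results

- Deng [De, Theorems A and B] assumes that $U$ carries a polarized complex variation of Hodge structures (VHS) whose period map has zero-dimensional fibres. He proves that $U$ is Picard and algebraically hyperbolic, and that the compactifications of some finite étale cover have these properties modulo the boundary. See also [BB, Br1]. Cadorel–Deng [CD] treat nilpotent harmonic bundles.
- Cadorel–Deng–Yamanoi [CDY, Theorem C] assume only a big reductive representation. They prove that log general type is then equivalent to pseudo-Picard and to pseudo-Brody hyperbolicity. Brunebarbe [Br2] proves the Brody statement for projective varieties with any big representation. These theorems give neither Kobayashi nor algebraic hyperbolicity.
- Yamanoi proved pseudo-Kobayashi hyperbolicity for closed subvarieties of log general type of abelian and semi-abelian varieties [Y3, Y4], and Kobayashi hyperbolicity for complements of ample divisors in abelian varieties [Y5]. He proved pseudo-algebraic hyperbolicity for projective varieties of general type and maximal Albanese dimension [Y2]. The latter is also known for certain ramified covers of tori, starting with [CZ].

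### New results

**Theorem 1.** *Let $(X,D)$ be a log pair with $K_X+D$ big, and suppose $\pi_1(U)$ has a big reductive representation. There are a proper Zariski closed set $Z\supset D$, a number $\varepsilon>0$ and an integer $m$ such that:*

**(K)** *$U$ is Kobayashi hyperbolic modulo $Z$.*

**(A)** *Every nonconstant morphism $f:C\to X$ from a smooth projective curve with $f(C)\not\subset Z$ satisfies*
$$2g(C)-2+\#f^{-1}(D)\ge\varepsilon\deg f.$$

**(P)** *A holomorphic map $f:\Delta^*\to X$ with image not in $Z$ extends across $0$ if $f^*D$ has multiplicity at least $m$ at every point of its support.*

With the converse from [CDY], this proves Lang's conjecture, that log general type is equivalent to pseudo-Kobayashi hyperbolicity, for all varieties with a big reductive representation.

In particular, Theorem 1 applies to every $U$ of log general type and maximal quasi-Albanese dimension: embed $H_1(U,\mathbb Z)/\text{torsion}$ in a torus. To my knowledge, (K) is new even for projective varieties of maximal Albanese dimension. Statement (P) contains the big Picard theorem of [CDY] for $U$.

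**Theorem 2.** *Let $U$ be a quasi-projective manifold and $\varrho:\pi_1(U)\to GL_N(\mathbb C)$ a representation.*

*(a) If $\varrho$ is big with semisimple monodromy, then $U$ has a finite étale cover all of whose projective compactifications are of general type, pseudo-Picard hyperbolic and pseudo-algebraically hyperbolic.*

*(b) Suppose that no irreducible curve in $U$ has virtually solvable monodromy on its normalization. Then $U$ is Picard and algebraically hyperbolic. Moreover, $U$ has a finite étale cover all of whose projective compactifications are Picard and algebraically hyperbolic modulo the boundary.*

Part (b) contains Theorem A and Theorem B(ii)–(iv) of [De]. Indeed, Deng's $U$ is quasi-projective [De, Proposition 3.5]. A VHS on a curve with virtually solvable monodromy becomes a sum of rank-one variations on a finite cover, by Deligne's semisimplicity theorem, so its period map is constant.

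I do not extend Theorem B(i) of [De], which concerns all subvarieties, and I do not claim (K) for the compactifications.

### Method

A sequence of counterexamples yields a differential field with a product formula, that is, a globally valued field [BDHS] with a derivation. Sections 2 and 3 carry out Nevanlinna theory algebraically in such fields. The main new step, in Section 6, constructs such a field from a sequence of large discs. It uses a generic choice of scale and harmonic measure on complements of lemniscates.

## 2. Nevanlinna fields

Fix a countable algebraically closed field $k_0\subset\mathbb C$ over which all the geometric data are defined. Limits of sequences are taken along a nonprincipal ultrafilter.

Let $K\supset k_0$ be a countable field with a $k_0$-linear derivation $\partial$. Valuations are real-valued and trivial on $k_0$. Call $v$ *regular* if $\partial\mathcal O_v\subset\mathcal O_v$. Say that $v$ has *type I* if $v(\partial g)\ge v(g)$ for all $g$, and *type II* if it is regular but not of type I.

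**Lemma 2.1.** *(a) A type II valuation is discrete, say with value group $\epsilon(v)\mathbb Z$. In $K$, and in every finite extension of its completion,*
$$v(\partial g)=v(g)-\epsilon(v)\qquad\text{if } g\ne0,\ v(g)\ne0.$$

*(b) Type I persists in algebraic extensions. Regularity persists in unramified extensions.*

*Proof.* Let $v$ be regular with $v(\partial g/g)=-\epsilon<0$ for some $g$. If $0<v(y)<\epsilon$, write $g=y^jy'$ with $0\le v(y')<\epsilon$. By regularity, both $\partial y/y$ and $\partial y'/y'$ have value $>-\epsilon$, a contradiction. So the value group is $\epsilon\mathbb Z$. Writing $g$ as a unit times a power of a uniformizer $t$ shows that $v(\partial t/t)=-\epsilon$.

In both types $\partial$ is continuous, so we may complete. The residue characteristic is zero, so finite extensions are tame. They are obtained by adjoining an integral element $y$ with residually separable minimal polynomial, and then radicals. In type II, one root of a uniformizer suffices. Monomials in these generators give an orthogonal basis.

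Differentiating the minimal polynomial shows that $\partial y$ is integral. A radical with $s^e=c$ satisfies $\partial s/s=\partial c/(ec)$. The remaining assertions follow by expanding in this basis. ∎

Let $\mu$ be a finite Borel measure on the set of valuations, a closed subset of $\mathbb R^{K^*}$. Call $g$ *small* if $v(g)\ge0$ almost everywhere. We call $(K,\partial,\mu)$ a *Nevanlinna field* if:

- **(N1)** for $g\in K^*$, the function $v\mapsto v(g)$ is integrable with integral $0$;
- **(N2)** almost every $v$ is regular;
- **(N3)** every $g$ with $\partial g=0$ is small.

The small elements then form a $\partial$-stable subfield $k$, on which almost every $v$ is trivial.

For a Galois extension of $K$, lift $\mu$ by averaging over the extensions of each valuation. Taking minimal polynomials shows that (N1) and (N3) persist, and that the new small elements are those algebraic over $k$. The extension $K\bar k/K$ is unramified almost everywhere. By Lemma 2.1 we may therefore assume that **$k$ is algebraically closed**.

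Let $V$ be a projective variety over $k_0$ or $k$, with homogeneous coordinates $x_i$ and function field contained in $K$. For a nonzero section $s$ of $\mathcal O_V(a)$, define $v(s)\ge0$ using a trivialization at the centre of $v$. By (N1),
$$\int v(s)\,d\mu=a\,h_V,\qquad h_V=-\int\min_i v(x_i/x_0)\,d\mu<\infty. \tag{2.1}$$

We construct measures with the next lemma.

**Lemma 2.2.** *Let $\mu_j$ be measures. For $g\in K^*$, let $\ell_j(g)\in L^1(\mu_j)$ satisfy $\lim_j\|\ell_j(g)\|_1<\infty$. There is a finite measure $\mu$ on $\mathbb R^{K^*}$ such that*
$$\int\psi\,d\mu=\lim_j\int\psi(\ell_j)\,d\mu_j$$
*for every continuous function $\psi$ of finitely many coordinates that is positively homogeneous of degree one.*

*Proof.* Enumerate $K^*=\{g_i\}$. After setting each $\ell_j(g_i)$ to zero for a negligible set of $j$, choose $c_i>0$ with $c_i\|\ell_j(g_i)\|_1\le2^{-i}$. Put $N_j=\sum c_i|\ell_j(g_i)|$. Push $N_j\mu_j$ forward by $\ell_j/N_j$ to the compact set $\prod[-1/c_i,1/c_i]$, and take the weak limit. ∎

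The valuation axioms are countably many conditions of the form $\psi=0$ with $\psi\ge0$. So is regularity, written as
$$v(\partial g)\ge\min(0,2v(g)). \tag{2.2}$$
Such conditions hold $\mu$-almost everywhere when their integrated defects tend to $0$.

## 3. Two smallness theorems

In this section $K$ is a Nevanlinna field containing $k_0(X)$. A rational symmetric differential $\beta$ on $X$ can then be evaluated on $\partial$, giving $\beta(\partial)\in K$.

For a semi-abelian variety $A$, let $\bar A$ be its standard equivariant compactification, a $(\mathbb P^1)^r$-bundle over an abelian variety. The invariant forms trivialize its logarithmic cotangent bundle.

**Proposition 3.1.** *Let $(X,D)$ be a log pair with $K_X+D$ big. Let $p:X\to Y$ be surjective, and let $\alpha:X\to\bar A$ satisfy $\alpha(U)\subset A$. Suppose $(p,\alpha)$ is generically finite onto its image, and let $E$ be the locus where it is not quasi-finite. Assume that:*

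1. *$k_0(Y)$ is small;*
2. *$\beta(\partial)$ is small for every invariant $1$-form $\beta$ on $A$;*
3. *almost every type II valuation is centred outside $D\setminus E$.*

*Then $k_0(X)$ is small.*

Step 1 below is a differential-algebraic Bloch–Ochiai argument in the spirit of [Bu]. Step 3 is an analogue of the codimension-two estimate in [NWY].

*Proof.* Let $P\in A(K)$ be the point defined by $\alpha$. By (2), there is an invariant vector field $\xi$ over $k$ with $\beta(\xi)=\beta(\partial)$ for all $\beta$. Put $\delta=\partial|_k+\xi$, a derivation of $\mathcal O_{\bar A_k}$. Evaluation at $P$ intertwines $\delta$ and $\partial$. Hence the closure $\bar V$ of $P$ in $\bar A_k$ is $\delta$-stable, meaning that its ideal is. Put $V=\bar V\cap A_k$ and $d=\dim V$.

If $d=0$, then $k_0(X)$ is algebraic over small elements and we are done. Suppose $d\ge1$.

*Step 1: $V$ is a coset of a connected subgroup $B$, and every $\delta$-stable closed subscheme $\Sigma\subset\bar A_k$ is $B$-invariant.*

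Over $K$, translation by $P$ conjugates $\partial+\xi$ to the coefficientwise derivation $\partial$. So the ideal of $\Sigma_K-P$ is stable under coefficientwise differentiation. By reduced echelon form, it is defined over the constants of $K$, and hence over $k$ by (N3).

Therefore $\{c:\Sigma-c=\Sigma-P\}$ is a coset of $\operatorname{Stab}(\Sigma)$ defined over $k$. It contains $P$, so it contains $V$. Taking $\Sigma=\bar V$ proves the first claim, and the second follows. The group $B$ is defined over $k_0$, being the closure of its torsion points.

Let $F$ be the closure in $\alpha^{-1}(A)_k$ of the given $K$-point of $X$. It maps properly onto $V$ and lies in a geometric generic fibre of $\alpha^{-1}(A)\to Y\times A/B$, taken over the image. Since $(p,\alpha)$ is generically finite, $F$ is a component of that fibre and has dimension $d$. Thus $F$ is smooth and $F\setminus D$ is of log general type. Also $\dim(p,\alpha)(E)\le\dim X-2$, so $\alpha(E\cap F)$ has codimension at least two in $V$.

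Let $e_1,\dots,e_d$ be a basis of invariant vector fields on $V$, extended to $k(F)$. For a logarithmic $j$-canonical form $\sigma$ on $F\setminus D$, put
$$\varphi=\sigma\big((e_1\wedge\dots\wedge e_d)^{\otimes j}\big)\in k(F)\subset K.$$
We show that $\varphi$ is small. Ratios of such functions generate $k(F)$, so this gives $k(F)=k$, a contradiction.

*Step 2: type I valuations.* For such a $v$, the ideals $\{g:v(g)\ge c\}$ on $\bar V$ are $\delta$-stable. By Step 1 they are stable under each $e_i$. So $v$ has type I for $e_i$ on $k(V)$, and hence on $k(F)$ by Lemma 2.1. Writing $\sigma$ in logarithmic coordinates at the centre of $v$ on a compactification of $F\setminus D$ gives $v(\varphi)\ge0$.

*Step 3: if $W\subset\bar V$ is closed of codimension at least two, almost no type II valuation is centred in $W$.*

Put $\mathcal I_j=\{g: g,\delta g,\dots,\delta^{j-1}g\in\mathcal I_W\}$. By Leibniz's rule, $\delta^j$ induces an $\mathcal O$-linear injection $\mathcal I_j/\mathcal I_{j+1}\to\mathcal O_W$. So lying in $\mathcal I_j$ imposes at most $Cja^{d-2}$ conditions on sections of $\mathcal O_{\bar V}(a)$. Some nonzero section $s$ with $a\le C\sqrt j$ satisfies them.

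Lemma 2.1 gives $v(s)\ge j\epsilon(v)$ for every type II valuation centred in $W$. By (2.1), the integral of $\epsilon(v)$ over these valuations is at most $C/\sqrt j$. Let $j\to\infty$.

*Step 4: type II valuations.* If $y$ is a local equation of a boundary component of $\bar A$ at the centre of $v$, then (2) gives $v(\partial y/y)\ge0$. By Lemma 2.1, almost every type II valuation is therefore centred in $V$, and so has a centre $x\in F$.

Let $W$ be the union of $\alpha(E\cap F)$ and the sets $\{\theta=\delta\theta=0\}$, where $\{\theta=0\}$ runs over the prime branch divisors of $F\to V$. By Step 1 none of these divisors is $\delta$-stable, so $W$ has codimension at least two. By Step 3 and (3), we may assume $\alpha(x)\notin W$ and $x\notin D$.

If $F\to V$ were not étale at $x$, then $x$ would lie on a ramification divisor $\{y=0\}$, with $\theta\in(y^2)$ for one of the $\theta$. Regularity would give $v(\partial\theta)>0$, so $\alpha(x)\in W$. Hence the map is étale at $x$, and $\varphi$ is regular there. ∎

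**Definition.** A *spectral datum* for $(X,D)$ relative to a surjection $p:X\to Y$ consists of:

- a generically finite map $X'\to X$, with $X'$ smooth and projective, which is Galois on function fields with group $G$ acting on $X'$;
- a finite $G$-stable set $\mathcal E\subset H^0(X',\Omega^1)$ on which $G$ acts faithfully.

We require that $\mathcal E$ and the pullback of $\Omega_Y^1$ span the cotangent space at a general point. We also require that the elementary symmetric functions $s_j$ of $\mathcal E$ be regular on $U$. They are then logarithmic along $D$, because at a general point of $D$ the cover has the form $z=w^e$.

**Proposition 3.2.** *Suppose $X$ is of general type and has a spectral datum. If $k_0(Y)$ and all $s_j(\partial)$ are small, then $k_0(X)$ is small.*

The proof adapts the ramification estimate of [Y1].

*Proof.* Let $K'=K\cdot k_0(X')$, whose Galois group over $K$ is a subgroup of $G$. Each $\eta(\partial)$, for $\eta\in\mathcal E$, is algebraic over $k$ and so lies in $k$. We claim that almost every type II valuation is unramified in $K'$.

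Fix $w\ne1$ in the Galois group. Let $S_w$ be the set of valuations of $K'$ that lie over a type II valuation and whose inertia group contains $w$. Choose $\eta\in\mathcal E$ with $w^*\eta\neq\eta$, and regard $\eta$ as a form on $A=\operatorname{Alb}(X')$. Put
$$\gamma=\mathrm{alb}\circ w-\mathrm{alb},\qquad V=\gamma(X'),\qquad d=\dim V.$$
Since $\gamma^*\eta=w^*\eta-\eta$, the form $\eta$ is nonzero on $V$. On the other hand $(\gamma^*\eta)(\partial)=0$, because $w$ fixes $\eta(\partial)$.

Every $v\in S_w$ is centred at $0\in V$, since inertia acts trivially on the residue field. Let $\phi$ be the formal primitive of $\eta$ vanishing at $0$. Its image in the completion of $K'$ has positive valuation and derivative zero. By Lemma 2.1 this image is zero.

Let $\mathfrak m$ be the maximal ideal at $0$. Since $\phi$ vanishes on no branch of $V$, the ring $\widehat{\mathcal O}_{V,0}/(\phi,\mathfrak m^j)$ has length $O(j^{d-1})$. So a nonzero section $s$ of $\mathcal O_V(a)$, with $a\le Cj^{1-1/d}$, lies in $(\phi,\mathfrak m^j)$. On $S_w$ we have $v(s)\ge j\,v(\mathfrak m)>0$. Letting $j\to\infty$ in (2.1) shows that $S_w$ is null.

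Thus $K'$ is a Nevanlinna field. By (N2), $\beta(\partial)$ is small for every holomorphic $1$-form $\beta$ on $X'$. Apply Proposition 3.1 to $(X',\emptyset)$. ∎

## 4. Input from non-abelian Hodge theory

A *modification* is a proper birational morphism from a smooth quasi-projective variety. We use the following known results.

**(H1)** A variety with a big representation with semisimple monodromy is of log general type. After a finite étale cover and a modification, any Zariski dense representation into a semisimple group is pulled back from a big one by a dominant morphism [CDY, Theorem A and Corollary B].

**(H2)** Representations with quasi-unipotent local monodromy are Zariski dense in $\operatorname{Hom}(\pi_1(U),GL_N)$ [EK], [BBT2, Theorem 1.11].

**(H3)** A semisimple $p$-adic local system with unipotent local monodromy determines a multivalued $1$-form. Its symmetric functions are regular on $U$. Its branches are holomorphic on a smooth projective model of a finite cover, since the underlying pluriharmonic map has finite energy. They vanish on a subvariety exactly when the monodromy on its normalization is bounded. See [BBT2, §10] and [Ba, §2.2]. Their common kernel is the *Katzarkov–Zuo foliation*.

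**(H4)** Fix $N$ and a finite place of $\overline{\mathbb Q}$. The common Katzarkov–Zuo foliation of all semisimple $\overline{\mathbb Q}$-local systems of rank at most $N$ with unipotent local monodromy is algebraically integrable. This is a case of [BBT2, Theorem 1.10], which extends work of Eyssidieux.

**(H5)** An irreducible local system that is isolated among those with trivial determinant and unipotent local monodromy underlies a complex VHS, because it is fixed by the $\mathbb C^*$-action [Mo], [Ba, §2.1]. If it is integral and all its Galois conjugates underlie complex VHS, it is a direct factor of a polarized $\mathbb Z$-VHS, by the linear-algebra construction in [Si, proof of Theorem 5].

**(H6)** The period map of a polarized $\mathbb Z$-VHS factors as a dominant algebraic map to a quasi-projective variety followed by a closed immersion [BBT1].

The next lemma follows [De, §6] and [Br1].

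**Lemma 4.1.** *Let $U$ be a quasi-projective manifold and $\varrho:\pi_1(U)\to\Gamma$, where $\Gamma$ is a finitely generated torsion-free linear group. There is a log pair $(X,D)$ with $U\subset X\setminus D$ such that $\varrho$ extends to $X\setminus D$ and the following holds.*

*For every $m$ there is a finite-index normal subgroup $\Gamma_m\subset\Gamma$ such that, whenever a holomorphic arc meets $D$ at an isolated point with monodromy in $\Gamma_m$, it does so with multiplicity at least $m$.*

*If $K_X+D$ is big, the compactifications of the $\Gamma_m$-cover are of general type for large $m$.*

*Proof.* Start with a normal crossing compactification. At each boundary stratum, the local monodromies define a homomorphism $\mathbb Z^j\to\Gamma$ with saturated kernel. Take a regular projective subdivision of the boundary cone complex in which the intersection of each positive orthant with the span of this kernel is a union of cones.

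On the resulting compactification, let $D$ consist of the boundary components with nontrivial monodromy. Then $\varrho$ extends across the other components. At each point of $D$, the monodromies around the branches satisfy $T_1^{n_1}\cdots T_j^{n_j}\ne1$ for all nonzero $(n_i)\in\mathbb N^j$. Those products with $0<\sum n_i<m$ lie in finitely many conjugacy classes. By residual finiteness, choose $\Gamma_m$ avoiding them.

Let $\nu:(X',D')\to(X,D)$ compactify the $\Gamma_m$-cover of $X\setminus D$. Then $\nu^*D\ge mD'$, so $K_{X'}\ge\nu^*(K_X+(1-1/m)D)$. This is big for large $m$. ∎

The next proof uses the dichotomy between unbounded and rigid integral representations, as in [CS, CDY].

**Proposition 4.2.** *Suppose $U$ has a big representation $\varrho$ with semisimple monodromy. After finite étale covers and modifications, $U=X\setminus D$ with $X$ of general type, and there is a spectral datum relative to a surjection $p:X\to Y$. Here $(Y,D_Y)$ is a log pair, $p(U)\subset Y\setminus D_Y$, and $Y\setminus D_Y$ carries a VHS with generically immersive period map. We allow $Y$ to be a point.*

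*Proof.* By Selberg's lemma, (H1) and Lemma 4.1, we may assume that $X$ is of general type. This persists under covers.

Consider triples consisting of a finite étale cover of $U$, an integer $N$, and a polarized $\mathbb Z$-VHS on the cover. Intersect the foliations (H4), over all finite places, with the foliation by fibres of the period map. Finitely many of these already give the generic intersection, so it is algebraically integrable.

Choose a triple for which this foliation has minimal rank, and rename the cover $U$. The foliation is unchanged by passing to a further cover, increasing $N$, or adding a summand to the VHS.

Suppose its rank is positive. On a Zariski open set, the leaves are the connected fibres of a topological fibration. So the image $\Pi$ of the fundamental group of a general leaf is normal in $\pi_1(U)$. The group $\varrho(\Pi)$ is infinite and normal in the monodromy group, hence not virtually solvable.

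Virtually solvable subgroups of a fixed general linear group have solvable subgroups of bounded index and bounded derived length. They therefore satisfy a common nontrivial group law. By the Tits alternative, $\varrho(\Pi)$ violates it. Violation is an open condition, so (H2) gives a representation $\varrho'$ with quasi-unipotent local monodromy such that $\varrho'(\Pi)$ is not virtually solvable.

After a further cover, $\varrho'$ has unipotent local monodromy and connected Zariski closure. By normality, $\Pi$ has Zariski dense image in some simple adjoint quotient of this closure. The adjoint representation of that quotient gives
$$\tau:\pi_1(U)\to SL_r(\mathbb C),$$
which has unipotent local monodromy and is irreducible on $\Pi$. Increase $N$ so that $N\geq r$. Let $R$ be the $\mathbb Q$-variety of homomorphisms to $SL_r$ with these two properties.

Let $\tau'\in R(\overline{\mathbb Q})$. At every finite place, $\tau'(\Pi)$ is bounded by (H3). By irreducibility it spans an order in the matrix algebra. The group $\tau'(\pi_1(U))\subset SL_r$ normalizes this order and is therefore bounded too. So every point of $R(\overline{\mathbb Q})$ is integral.

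A nonconstant trace function on a component of $R$ would take non-integral values. Hence $R$ consists of finitely many conjugacy classes. By (H5), $\tau$ is a factor of a $\mathbb Z$-VHS. By minimality, the period map of that VHS is constant on the leaves. This makes $\tau(\Pi)$ finite, a contradiction.

So the foliation has rank zero. Pass to a cover on which the VHS has torsion-free monodromy, and obtain $p$ by resolving the variety in (H6). Choose finitely many forms (H3) that cut out the foliation together with $dp$. Let $X'$ be an equivariant smooth model of their splitting field, and let $\mathcal E$ be the set of their branches. ∎

**Reduction 4.3.** *Under the hypotheses of Theorem 1, after finite étale covers and modifications of $U$, there are morphisms $q:X\to X_1$ and $\alpha:X\to\bar A$ with the following properties. The pair $(X_1,D_1)$ is as in Proposition 4.2 or is a point, $q$ is surjective, $q(U)\subset U_1=X_1\setminus D_1$, $\alpha(U)\subset A$, and $(q,\alpha)$ is generically finite onto its image.*

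*Proof.* Make the algebraic monodromy group $G$ connected. Apply (H1) and Proposition 4.2 to the representation in $G^{\rm ad}$, and pull the resulting covers and modifications back to $U$. Let $\alpha$ be the quasi-Albanese map, resolved at the boundary.

On a component of a very general fibre of $(q,\alpha)$, the monodromy is trivial in $G^{\rm ad}$ and finite in $G/[G,G]$. It is therefore finite, and bigness makes the component a point. ∎

These operations preserve the bigness of $K_X+D$.

## 5. Proof of (A) and (P)

Work on the model of Reduction 4.3. There is no Nevanlinna field $K\supset k_0(X)$ with all three of the following properties:

- (i) $k_0(X)$ is not small;
- (ii) $k_0(Y)$ is small;
- (iii) for almost every $v$, every local section $\vartheta$ of $\Omega_X^1(\log D)$ at the centre of $v$ satisfies $v(\vartheta(\partial))\ge0$.

Indeed, (iii) makes all $s_j(\partial)$ and $\beta(\partial)$ small, and keeps type II centres off $D$. Proposition 3.2 then makes $k_0(X_1)$ small. Proposition 3.1, applied to $(q,\alpha)$, contradicts (i).

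Condition (iii) can be tested on finitely many sections generating a twist of $\Omega^1_X(\log D)$, so Lemma 2.2 applies to it. For (ii) we use [De, Theorem 1.4]: $T_Y(-\log D_Y)$ has a continuous Finsler pseudometric such that
$$dd^c\log|\gamma'|^2\ge\gamma^*\omega_Y \tag{5.1}$$
for nonconstant holomorphic curves $\gamma$ in $Y\setminus D_Y$ meeting a fixed Zariski open set. Here $\omega_Y$ is a Kähler form on $Y$.

Call a sequence of maps *generic* if each proper closed $k_0$-subvariety contains only finitely many of their images. There are countably many such subvarieties, so the failure of (A) or (P) gives a generic sequence of counterexamples.

**Proof of (A).** The assertion descends through modifications and finite étale covers. If it fails on our model, there is a generic sequence $f_n:C_n\to X$ with
$$g(C_n)+\#f_n^{-1}(D)+1=o(T_n),\qquad T_n=\deg f_n.$$
When $2g-2+\#f^{-1}(D)\le0$, this is arranged by composing with an endomorphism of large degree of the open curve.

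Choose a nonzero rational vector field $\partial_n$ on $C_n$ with at most $2g(C_n)$ poles. Call *exceptional* these poles, counted with multiplicity, and the points of $f_n^{-1}(D)$. There are $o(T_n)$ exceptional points.

Let $K$ be the differential subfield generated by $k_0(X)$ in the ultraproduct of the fields $(\mathbb C(C_n),\partial_n)$. For $g=(g_n)$, put $\ell_n(g)=\operatorname{ord}(g_n)/T_n$ on $C_n$ with counting measure. Since $\deg g_n=O(T_n)$, Lemma 2.2 applies.

Properties (N1), (N3) and (i) are immediate. The total defects in (2.2) and (iii) are bounded by the number of exceptional points divided by $T_n$. Integrating (5.1) bounds $\deg(pqf_n)$ by a constant times that number, which gives (ii). This is a contradiction. ∎

**Proof of (P).** If (P) fails for the original pair, there is a generic sequence of maps from $\{|z|>1/2\}$ with essential singularities at infinity, the $n$-th having multiplicities at least $n$ along the boundary.

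They lift to maps $f_n:B_n\to X$ into our model. The covers $B_n\to\{|z|>1/2\}$ have bounded degree and ramify only over points mapping to the boundary. Take $\partial_n=d/dz$, and define the exceptional points and $K$ as before, using fields of meromorphic functions.

Let $T_n(r)$ be the characteristic function of $f_n$ over $1\le|z|\le r$. The essential singularity gives $T_n(r)/\log r\to\infty$. By the first main theorem, the exceptional points have counting function at most $(C/n)T_n(r)+O_n(\log r)$.

Give each point over $1<|z|<r$ the mass $\log(r/|z|)$, and put $\ell_n(g)=\operatorname{ord}(g_n)/T_n(r)$ there. Give the preimage of $|z|=r$ the measure $d\theta/2\pi$, and put $\ell_n(g)=-\log|g_n|/T_n(r)$ there.

The estimates below hold with errors $O_{n,g}(\log r+\log T_n(r))$, for $r$ outside a set of finite measure. Jensen's formula gives (N1). The logarithmic derivative lemma for algebroid functions gives $T(r,g_n)\le C_gT_n(r)$, and controls the defects in (2.2) and (iii) on the circle. The interior defects are bounded by the counting function of the exceptional points. By (5.1) and Jensen's formula, so is $T(r,pqf_n)$, up to a constant factor.

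Choose $r=r_n$ so that the first $n$ errors are at most $T_n(r_n)/n$, and apply Lemma 2.2. Again (N3) and (i) are immediate, and we obtain a contradiction. ∎

## 6. Proof of (K)

Let $\mathcal N(U)$ be the set of $x\in U$ for which there are discs $g_j:\Delta\to U$ with $g_j(0)\to x$ and $|g_j'(0)|\to\infty$. Near any other point, the Kobayashi–Royden metric dominates a hermitian metric. So it suffices to prove that $\mathcal N(U)$ is not Zariski dense. This property descends through finite étale covers and modifications, since discs lift.

**Proposition 6.1.** *Let $(X,D)$ and $(Y,D_Y)$ be log pairs, and let $p:X\to Y$ be a surjection with $p(U)\subset U_Y=Y\setminus D_Y$. Suppose $\mathcal N(U_Y)$ is not Zariski dense. Assume one of the following:*

*(a) $X$ is of general type and has a spectral datum relative to $p$;*

*(b) $K_X+D$ is big, and there is $\alpha:X\to\bar A$ with $\alpha(U)\subset A$ and $(p,\alpha)$ generically finite onto its image.*

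*Then $\mathcal N(U)$ is not Zariski dense.*

This implies (K). For a VHS, $\mathcal N$ lies in the locus where the period map is not immersive [GS]. In Reduction 4.3, apply (a) to $X_1\to Y$ and then (b) to $q:X\to X_1$.

To prove the proposition, suppose $\mathcal N(U)$ is dense. We construct a Nevanlinna field contradicting Proposition 3.2 or 3.1.

### Step 1. Comparison forms

Embed $X$ nondegenerately in $\mathbb P^l$, with affine coordinates $x_1,\dots,x_l$. Normalize $dd^c\log|z|$ to be the Dirac mass, and let $\omega=dd^c\log\|\cdot\|$. Write $\mathcal G_\Omega[\Theta]$ for the Green potential of a positive form $\Theta$ on a plane open set $\Omega$. The characteristic function of a disc $f$ is $T(\rho,f)=\mathcal G_{\Delta(\rho)}[f^*\omega](0)$.

In case (a), put $\omega_0=\sum_{\eta\in\mathcal E}i\eta\wedge\bar\eta$. This descends to a continuous form on $U$. Its density on any holomorphic disc is subharmonic, being the sum of the squared moduli of the roots of a monic polynomial with holomorphic coefficients.

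In case (b), let $\omega_0$ be the pullback of the Kähler form
$$\omega_{\rm flat}+\sum_i dd^c\log(1+e^{2u_i})$$
on $\bar A$. Here $\omega_{\rm flat}$ comes from the abelian quotient. The $u_i$ are the pluriharmonic functions on $A$ given by the logarithms of the flat norms of the torus coordinates.

In both cases there are smooth functions $\psi_1,\psi_2\le0$ on a Zariski open set $U^\circ\subset U$ with
$$\omega\le C(\omega_0+p^*\omega_Y)+dd^c\psi_1,\qquad \omega_0\le C\omega+dd^c\psi_2. \tag{6.1}$$
Indeed, on $X'$ in case (a) and on $X$ in case (b), the forms $\omega$ and $\omega_0+p^*\omega_Y$ are smooth, closed, semipositive and generically positive. Their classes contain Kähler currents with analytic singularities [Bo]. In case (a), average the potentials over $G$.

Since the $\psi_i$ are bounded above, (6.1) holds as an inequality of currents on every disc in $U$ meeting $U^\circ$. By the maximum principle,
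$$\Theta_1\le\Theta_2+dd^c\psi,\ \ \psi\le0\quad\Longrightarrow\quad \mathcal G_\Omega[\Theta_1]\le\mathcal G_\Omega[\Theta_2]-\psi. \tag{6.2}$$

### Step 2. The discs

Enumerate the hypersurface sections of $X$ defined over $k_0$. Choose $y_n\in\mathcal N(U)\cap U^\circ$ outside the first $n$ of them, with $p(y_n)\notin\mathcal N(U_Y)$. Let $g_j$ be discs witnessing $y_n\in\mathcal N(U)$.

After restriction to a fixed smaller disc, the maps $pg_j$ land in a small coordinate ball. So we may assume $T(1,pg_j)\le1$. Since $T(\rho,g_j)\ge\log(\rho|g_j'(0)|)-C$, the radius at which $T(\rho,g_j)=1$ tends to $0$.

Rescale this radius to $1$, with $j$ very large. We obtain $f_n:\Delta(R_n)\to U$, with characteristic $T_n$ and $L_n=\log R_n\to\infty$, such that
$$T_n(1)=1,\qquad T(R_n,pf_n)\le1,\qquad |\lambda(f_n(0))|\le\log L_n\quad(n\gg0). \tag{6.3}$$
Here $\lambda$ is any of $\psi_1,\psi_2$, the $u_i\circ\alpha$, or $\log\|s\|$ for a nonzero section $s$ of some $\mathcal O_X(a)$ over $k_0$.

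The area of $f_n$ on $\Delta(1)$ is bounded below. Otherwise Brody's lemma would make a subsequence converge locally to a constant, forcing $T_n(1)\to0$. Hence $T_n(\rho)\ge1+c\log\rho$ for $\rho\geq1$.

For $0<t<1$, put $\rho_n(t)=\exp(L_n^t)$. By convexity of $T_n$ in $\log\rho$,
$$T_n(2)+\log L_n=o\big(T_n(\rho_n(t))\big),\qquad T_n(\rho_n(t))=o\big(T_n(\rho_n(t'))\big)\quad(t<t'). \tag{6.4}$$

### Step 3. A generic scale

Let $\mathcal R=k_0\{x_1,\dots,x_l\}$ be the countable ring of differential polynomials. Substituting $f_n$ into $P\in\mathcal R$ gives a meromorphic function $P_n$.

For $2\le\rho<R_n$, let $F^\rho$ be a reduced representation of $f_n$ on $\overline{\Delta(\rho)}$ with norm $1$ on the boundary. Let $b_\rho$ be its zeroth coordinate. Then $|b_\rho|\le1$ and $-\log|b_\rho(0)|=T_n(\rho)+O(\log L_n)$. By Cauchy's estimates, for $d$ large in terms of $P$,
$$b_\rho^dP_n\text{ is holomorphic},\qquad |b_\rho^dP_n|\le C_P\,\delta^{-d}\ \text{ on }\Delta(\rho-\delta),\quad 0<\delta\le1. \tag{6.5}$$

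Let $\sigma$ be normalized area measure on $\Delta(1)$, and put $c_P(n)=\int\log^+(1/|P_n|)\,d\sigma$. Let $t_P$ be the supremum of the $t$ for which $c_P(n)/T_n(\rho_n(t))\to\infty$, with $t_P=0$ if there is none. **Fix $t\in(0,1)$ different from every $t_P$.**

Put $\rho^*=e^3\rho_n(t)$ and $T^*=T_n(\rho^*)$. Choose $r\in[\rho_n(t),e\rho_n(t)]$ such that, with $T=T_n(r)$,
$$T_n(re^{-1/T})\ge T/2,\qquad -\log\|F^{\rho^*}\|\le CT^*\ \text{ on }|z|=r. \tag{6.6}$$

Such an $r$ exists. By Borel's growth lemma, the first condition fails on a set of logarithmic measure $o(1)$. For the second, $-\log\|F^{\rho^*}\|$ is a Green potential with value $T^*$ at $0$. The Green function $\mathsf g$ of $\Delta(\rho^*)$ satisfies
$$\int_{\rho_n(t)}^{e\rho_n(t)}\max_{|z|=r}\mathsf g(z,\zeta)\,\frac{dr}r\le C\,\mathsf g(0,\zeta),$$
so Markov's inequality applies.

We have $\log r\le CT\le CT^*$. The ratio $T^*/T$ may be unbounded.

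We will need the uniform bound
$$\mathcal G_{\Delta(r)}[f_n^*\omega_0]\le CT^*\quad\text{on }\Delta(r). \tag{6.7}$$
In case (a), (6.1)–(6.3) bound the mass of $f_n^*\omega_0$ on $\Delta(2r)$ by $CT^*$. Its subharmonic density is then at most $CT^*/r^2$ on $\Delta(r)$, which gives (6.7).

In case (b), the same argument treats the flat part. Each $\log(1+e^{2u_i})$ pulls back to a nonnegative subharmonic function with mean at most $CT^*$ on $|z|=\rho^*$. It is therefore at most $CT^*$ on $\Delta(r)$, and so is the Green potential of its Laplacian.

### Step 4. The differential field

Put $I=\{P:t_P>t\}$. We claim that
$$P\notin I\ \Longrightarrow\ \int\big|\log|P_n|\big|\,d\sigma=o(T), \tag{6.8}$$
$$P\in I\ \Longrightarrow\ \frac1{T^*}\log\sup_{\Delta(r)}|b_r^dP_n|\to-\infty. \tag{6.9}$$

For (6.8), the negative part is $o(T)$ by (6.4), since $t_P<t$. The positive part is $O(T_n(2)+\log L_n)$ by (6.5) with $\rho=2$.

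For (6.9), choose $t<t'<t_P$ and put $\rho'=\rho_n(t')$. Take $C_P\geq1$. The function $w=\log C_P-\log|b_{\rho'}^dP_n|$ is superharmonic on $\Delta(\rho'-1)$ and dominates $\log^+(1/|P_n|)$. The mean value inequality on discs of radius $2$ gives $w\ge c_P(n)/4$ on $\overline{\Delta(1)}$. Since $\log r=o(\log\rho')$, the minimum principle gives $w\ge c_P(n)/8$ on $\Delta(r)$.

On $\Delta(r)$, we have $\log|b_r/b_{\rho^*}|\le CT^*$ by (6.6). The function $\log|b_{\rho^*}/b_{\rho'}|$ is nonnegative and harmonic on $\Delta(\rho^*)$, with value at most $T_n(\rho')$ at $0$. By Harnack's inequality it is at most $CT_n(\rho')$ on $\Delta(r)$. Now (6.9) follows from $T^*\le T_n(\rho')=o(c_P(n))$.

Thus $T^{-1}\int\log|P_n|\,d\sigma$ tends to $-\infty$ for $P\in I$ and to $0$ otherwise. Together with (6.9) and Cauchy's estimate, this shows that $I$ is a prime differential ideal.

If $P\in k_0[x_1,\dots,x_l]$ is nonzero on $X$, then (6.3) gives
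$$\int\log|P_n|\,d\sigma\ge\log|b_2^dP_n|(0)\ge-o(T),$$
so $P\notin I$. Therefore $K=\operatorname{Frac}(\mathcal R/I)$ is a differential field containing $k_0(X)$.

### Step 5. The measures

Let $\Delta^-=\Delta(re^{-1/T})$ and $\Delta^+=\Delta(re^{-1/(2T)})$. Given a finite set $S\subset\mathcal R\setminus I$, put
$$\Xi=T^{-a}\,b_r\prod_{P\in S}b_r^dP_n,\qquad H=-\log|\Xi|.$$
By (6.5), we can choose $a$ so that $|\Xi|,|\Xi'|\le1$ on $\Delta^+$. By (6.8), $\int H\,d\sigma\le C_ST$. The restriction $\sigma_0$ of $\sigma$ to $\{H<2C_ST\}$ has mass at least $1/2$.

For $M>\max(2,2C_S)$, put
$$\Delta_M=\Delta\big(re^{-(1/2+1/M)/T}\big),\qquad \Omega_M=\Delta_M\cap\{H<MT^*\}.$$
Let $\mu_M$ be harmonic measure on $\partial\Omega_M$, averaged over base points with $\sigma_0$. For $w\ge0$ superharmonic on $\Delta^+$, the integral $\int w\,d\mu_M$ decreases with $M$, and
$$\int w\,d\mu_M\le\int w\,d\sigma\le w(0).\quad\text{In particular}\quad \mu_M\{H=MT^*\}\le\frac{C_ST}{MT^*}. \tag{6.10}$$

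Represent $g\in K^*$ as $P/Q$, and put $g_n=P_n/Q_n$ and $\ell(g)=-\log|g_n|/T$. We always take $S$ large enough to contain the numerators and denominators in use that lie outside $I$.

Call an error *negligible* if, after division by $T$, it tends to $0$ as first $n\to\infty$ and then $M\to\infty$. Below, the constants $c,C$ do not depend on $n,S,M$. The symbols $O,o$ refer to $n\to\infty$ with the other parameters fixed.

### Step 6. The axioms

*Valuations.* On $\overline\Omega_M$, both $\log|b_r|$ and $\log|P_n|$, for $P\in S$, are $O(T^*)$. By (6.9), elements of $I$ are smaller there than any fixed power of $e^{-T^*}$. So $\ell$ satisfies the valuation axioms, and is independent of the representatives, up to a uniform error $O(1/T)$.

*(N1).* Apply (6.10) to $C\log T-\log|b_r^dP_n|$ and to the same function for $Q$. This gives $\int|\ell(g)|\,d\mu_M\le C_g$, independently of $S$ and $M$. Since $\log|g_n|$ is harmonic near $\overline\Omega_M$,
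$$\int\log|g_n|\,d\mu_M=\int\log|g_n|\,d\sigma_0=o(T).$$

*(N2).* Write $g_n=a_1/a_0$, where $(a_0,a_1)=T^{-C}b_r^d(Q_n,P_n)$ has norm at most $1$ on $\Delta^+$. The function $u=-\log\|(a_0,a_1)\|$ is nonnegative and superharmonic, with $\int u\,d\sigma=O(T)$. Put $g_n^\#=|g_n'|/(1+|g_n|^2)$.

Let $M'>M$ and $z\in\overline\Omega_M$. Let $\nu_z$ be harmonic measure of $\Omega_{M'}$ at $z$. Apply the sub-mean inequality to the logarithm of the modulus of the holomorphic function
$$\zeta\mapsto\frac{a_1(\zeta)a_0(z)-a_1(z)a_0(\zeta)}{\zeta-z}.$$
This gives
$$\log g_n^\#(z)\le\Big(u(z)-\int u\,d\nu_z\Big)-\int\log|\zeta-z|\,d\nu_z(\zeta).$$

If $\zeta\in\partial\Delta_{M'}$, then $-\log|\zeta-z|\le O(\log T)$. The rest of $\partial\Omega_{M'}$ has $\nu_z$-measure at most $H(z)/(M'T^*)$. On it, $|\zeta-z|\ge\frac12e^{-MT^*}$, because $|\Xi'|\le1$. Since the bracket is nonnegative,
$$\log^+g_n^\#(z)\le u(z)-\int u\,d\nu_z+\frac M{M'}H(z)+O(\log T).$$

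Put $J(M)=\lim_nT^{-1}\int u\,d\mu_M$. This function is finite, nonnegative and nonincreasing. Integrating against $\mu_M$, and using $\int\nu_z\,d\mu_M(z)=\mu_{M'}$, gives
$$\lim_n\frac1T\int\log^+g_n^\#\,d\mu_M\le J(M)-J(M')+C_S\frac M{M'}.$$
Let $M'\to\infty$ and then $M\to\infty$. This shows that $\int\log^+g_n^\#\,d\mu_M$, which controls the defect in (2.2), is negligible.

*(N3).* If $\partial g=0$, then $g_n'$ is smaller on $\Omega_M$ than any fixed power of $e^{-T^*}$. Green's formula gives
$$\int\log(1+|g_n|^2)\,d\mu_M\le\int\log(1+|g_n|^2)\,d\sigma_0+Cr^2\sup_{\Omega_M}|g_n'|^2=o(T).$$

### Step 7. The hypotheses of Section 3

Let $g\in k_0(Y)$. By (6.3), $g\circ pf_n$ is a ratio $a_1/a_0$ of functions bounded by $1$ on $\Delta(r)$, with $-\log|a_0(0)|=o(T)$. So $\int\log^+|g_n|\,d\mu_M=o(T)$ by (6.10). This will make $k_0(Y)$ small.

Next let $\vartheta$ be a section of $\operatorname{Sym}^j\Omega_X^1(\log D)\otimes\mathcal L$, where $\mathcal L$ is a hermitian line bundle. Put $u=\log^+\|\vartheta(f_n')\|$. The sheaf $\Omega^1_X(\log D)$ is locally generated by forms $dg/g$, with $g$ in a finite subset of $k_0(X)^*$.

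The Gol'dberg–Grinshtein estimate [GG] states that, if $h(0)=1$ and $\rho<r$,
$$m(\rho,h'/h)\le\log^+\frac{r\,T(r,h)}{\rho(r-\rho)}+6.$$
Apply it to $h=(g\circ f_n)/g(f_n(0))$, whose characteristic is $O(T)$ by (6.3). It follows that the mean of $u$ on $\partial\Delta_M$ is $O(\log T)$.

If $\mathcal L$ is trivial, $u$ is bounded by its Poisson integral, so $\int u\,d\mu_M=O(\log T)$. This will make the $s_j(\partial)$ in case (a), and the $\beta(\partial)$ in case (b), small.

In case (b), let $\mathcal L$ be a high power of the pullback of an ample bundle on $Y\times\bar A$. By Stein factorization, global sections generate $\Omega_X^1(\log D)\otimes\mathcal L$ off $E$. For such a section, $u$ is bounded by its Poisson integral plus
$$C\,\mathcal G_{\Delta_M}[f_n^*p^*\omega_Y]+C\,\mathcal G_{\Delta_M}[f_n^*\omega_0].$$
The first term has $\mu_M$-integral $O(1)$. The second vanishes on $\partial\Delta_M$, so by (6.7) and (6.10) its integral is at most $CC_ST/M$. Hence $\int u\,d\mu_M$ is negligible.

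In the limit, $\partial y/y$ will therefore be integral at almost every valuation centred in $D\setminus E$, where $y$ is a local equation of $D$. By Lemma 2.1, this gives hypothesis (3) of Proposition 3.1.

### Step 8. The height survives

Put $\Phi=\mathcal G_{\Delta^-}[f_n^*\omega_0]$. By (6.1)–(6.3) and (6.6), $\Phi(0)\ge cT$. Moreover,
$$\int\Phi\,d\sigma\ge\Phi(0)-\mathcal G_{\Delta(1)}[f_n^*\omega_0](0)\ge cT-o(T).$$
The mean value inequality on discs of radius $2$ gives $\Phi\ge cT$ on $\Delta(1)$, with a smaller $c$.

By (6.7), $\Phi\le CH/M$ on the boundary of $\Omega_M\cap\Delta^-$. The maximum principle gives $\mathcal G_{\Omega_M}[f_n^*\omega_0]\ge\Phi-CH/M$ inside. Hence, using (6.2),
$$\frac{cT}2-\frac{CC_ST}M\le\int\mathcal G_{\Omega_M}[f_n^*\omega_0]\,d\sigma_0\le C\int\mathcal G_{\Omega_M}[f_n^*\omega]\,d\sigma_0-\int\psi_2\circ f_n\,d\sigma.$$
Since $dd^c\psi_2\ge-C\omega$, the last term is at most $|\psi_2(f_n(0))|+CT_n(1)=o(T)$. By Green's formula,
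$$\int\log\|(1,x_1,\dots,x_l)\|\circ f_n\,d\mu_M\ge c'T \tag{6.11}$$
for large $M$ and $n$, with $c'>0$ independent of $S$.

### Conclusion

Exhaust $\mathcal R\setminus I$ by finite sets $S_j$. Choose $M_j$, and then $n_j$, so that the first $j$ negligible errors are at most $T/j$, the first $j$ of the $L^1$ bounds hold, and (6.11) holds.

Lemma 2.2 and Step 6 make $K$ a Nevanlinna field. By Step 7, Proposition 3.2 applies in case (a), and Proposition 3.1 in case (b). So $k_0(X)$ is small, contradicting (6.11). This proves Proposition 6.1 and Theorem 1. ∎

## 7. Proof of Theorem 2

By Selberg's lemma, assume that $\Gamma=\varrho(\pi_1(U))$ is torsion-free.

**(a)** Take $(X,D)$ from Lemma 4.1. It is of log general type by (H1), so Theorem 1 gives $Z,\varepsilon,m$. Increase $m$ so that $\frac{\varepsilon m}2\mathcal O_X(1)-D$ is ample and the last assertion of Lemma 4.1 holds. Let $U'$ be the $\Gamma_m$-cover of $U$, or any further finite étale cover. Let $X'$ be any projective compactification of $U'$. It is of general type.

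A holomorphic curve in $X'$ meeting $U'$ projects to a holomorphic curve in $X$. By Lemma 4.1, the projection has multiplicities at least $m$ along $D$. Suppose it is not contained in $Z$. For a punctured disc, the projection extends by (P). For a compact curve, the projection $f$ has $\#f^{-1}(D)\le\frac\varepsilon2\deg f$, so (A) gives $2g-2\ge\frac\varepsilon2\deg f$.

To transfer these statements to $X'$, let $\hat X$ be the normalization of $X$ in $U'$. Let $\tilde X$ be the closure of $U'$ in $\hat X\times X'$. An extension across the puncture lifts to $\hat X$ by finiteness, and then to $\tilde X$ by properness.

The map $\tilde X\to\hat X$ is an isomorphism over $U'$, and $\mathcal O_X(1)$ is ample on $\hat X$. So for large $a$, the bundle $\mathcal O_X(a)\otimes\mathcal O_{X'}(-1)$ on $\tilde X$ has no base point in $U'$. Hence $\deg_{X'}\le a\deg_X$ on curves meeting $U'$. This proves (a).

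**(b)** Let $V\subset U$ be an irreducible closed subvariety of positive dimension. Restrict $\varrho$ to $V_{\rm reg}$ and divide by the solvable radical of the Zariski closure. The result has semisimple monodromy. It is big, since otherwise some curve would have virtually solvable monodromy.

Apply Lemma 4.1 to $\pi_1(V_{\rm reg})\to\Gamma$, and argue as in (a). We obtain a proper closed set $V'\subset V$, containing the singular locus, and a finite-index normal subgroup $\Gamma_V\subset\Gamma$. In every compactification of a cover at least as deep as $\Gamma_V$, the extension property and a linear genus bound hold for curves lying generically over $V\setminus V'$.

Start with $V=U$ and repeat with the positive-dimensional components of $V'$. The process ends after finitely many subvarieties. The cover $U'$ defined by the intersection of their groups $\Gamma_V$ has the required properties modulo the boundary.

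Finally, a punctured disc in $U$ lifts to $U'$ after a substitution $z\mapsto z^e$, so $U$ is Picard hyperbolic. Curves in $U$ lift to $U'$ after a finite étale cover, and their logarithmic Euler characteristics multiply by its degree. So $U$ is algebraically hyperbolic. ∎
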